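\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\title{Regularizing effect for scalar balance laws\\ with a heterogeneous flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study bounded entropy solutions of scalar balance laws whose smooth flux and
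source depend on time, position and the unknown. The flux satisfies the usual non
degeneracy condition with exponent $\alpha$. In one and two space dimensions,
solutions gain $s$ derivatives for every $s<\alpha$. This is the exponent conjectured
by Lions, Perthame and Tadmor for homogeneous fluxes, and it is optimal. In any
dimension, they gain $s$ derivatives for every $s<2\alpha/(2+\alpha)$. The proof
removes the force term from the kinetic equation, lifts the equation to a nilpotent
group, and uses the $L^1$ contraction along the centre of this group.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous \'etudions les solutions entropiques born\'ees de lois de bilan scalaires dont
le flux et la source, r\'eguliers, d\'ependent du temps, de la position et de
l'inconnue. Si le flux est non d\'eg\'en\'er\'e d'exposant $\alpha$, ces solutions
gagnent $s$ d\'eriv\'ees pour tout $s<\alpha$ en dimensions un et deux, ce qui est
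optimal, et pour tout $s<2\alpha/(2+\alpha)$ en dimension quelconque.
\end{abstract}

\tableofcontents

\section{Introduction}

A nonlinear flux damps oscillations. For this reason, bounded entropy solutions, in
the sense of Kruzhkov \cite{Kr}, of
\begin{equation}\label{eq}
\partial_tu+\dv_x[A(t,x,u)]=g(t,x,u),\qquad X=(t,x)\in\Omega\subset\R\times\R^d,
\end{equation}
are expected to have fractional derivatives, however rough their initial data are.
Throughout the paper, $\Omega$ is open, $A$ and $g$ are $C^\infty$ on
$\Omega\times\R$, and $u$ takes its values in a compact interval $I$ of positive
length. With $a=\partial_uA$, nonlinearity is measured by an exponent
$0<\alpha\le1$ such that
\begin{equation}\label{alpha}
\big|\{v\in I;\ |\sigma_0+a(X,v)\cdot\sigma|\le\eps\}\big|\le C\eps^\alpha
\qquad\mbox{for all }(\sigma_0,\sigma)\in S^d,\ \eps>0,
\end{equation}
locally uniformly in $X$. The basic result, from \cite{LPT}, is the following.

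\medskip\noindent{\bf Theorem [Lions, Perthame, Tadmor]}\\
{\it Let $A=A(u)$ satisfy \eqref{alpha} and let $g=0$. Entropy solutions with data
in $L^1\cap L^\infty$ belong to $W^{s,1}_{loc}(]0,\infty[\times\R^d)$ for all
$s<\alpha/(2+\alpha)$.}
\medskip

These authors conjectured that the right range is $s<\alpha$. No larger exponent is
possible \cite{DW,Ju}. For smooth homogeneous fluxes in one dimension the conjecture
is true, see \cite{Ja,Ma}. In several dimensions, Tadmor and Tao \cite{TT} obtained
$s<\alpha/(1+2\alpha)$ under an additional condition on $a'$. Homogeneous fluxes
with a source are treated in \cite{GP,GL}.

Much less is known when the flux depends on $x$. The kinetic formulation then
contains a force term \cite{Da}, and the transport fields attached to two values of
$u$ do not commute. Panov \cite{Pa} proved compactness. Erceg, Karlsen and
Mitrovi\'c \cite{EKM} recently obtained a positive Sobolev exponent, even for
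discontinuous fluxes. They point out that it is far below the exponents of the
homogeneous theory, and leave its improvement open. Alphonse, Guelmame and Vovelle
\cite{AGV} give an explicit exponent for the linear transport equation, which
deteriorates with the dimension.

We show that the conjectured exponent holds for every smooth heterogeneous law when
$d\le2$. We use the following form of \eqref{alpha}:
\begin{equation}\label{Hk}
\partial_va(X,v),\dots,\partial_v^ka(X,v)\ \mbox{ span }\R^d
\qquad\mbox{for all }(X,v)\in\Omega\times I.
\end{equation}
Conditions \eqref{alpha} and \eqref{Hk} are equivalent when $k$ is the integer part
of $1/\alpha$, see Section \ref{s5}. In particular $1/k\ge\alpha$.

\begin{Th}[Optimal result for $d\le2$]\label{T1}
Let $d\in\{1,2\}$ and assume \eqref{Hk}. Every entropy solution of \eqref{eq} with
values in $I$ satisfies
$$u\in W^{s,k}_{loc}(\Omega)\qquad\mbox{for all } s<\frac1k .$$
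The local norms are bounded independently of $u$.
\end{Th}

\begin{Rk}
The bound fails for $s>1/k$, even in $W^{s,1}_{loc}$ (Section \ref{s5}). The
integrability $k$ cannot be raised either, since a shock belongs to $W^{s,q}$ only
when $sq<1$.
\end{Rk}

\begin{Th}[Result in any dimension]\label{T2}
Let $d\ge1$ and assume \eqref{Hk}. Every entropy solution of \eqref{eq} with values
in $I$ satisfies
$$u\in W^{s,k+1/2}_{loc}(\Omega)\qquad\mbox{for all } s<\frac1{k+1/2}.$$
The local norms are bounded independently of $u$.
\end{Th}

\begin{Rk}
For $\alpha=1/k$, this exponent is $2\alpha/(2+\alpha)$. It is twice the exponent of
\cite{LPT}, and it exceeds the exponent $1/(k+2)$ of \cite{TT}, both of which concern
homogeneous fluxes.
\end{Rk}

\begin{Rk}
For a general heterogeneous flux in dimension $d\ge3$, we do not reach $1/k$, and we
do not claim that Theorem \ref{T2} is optimal. Remark \ref{rkcomm} locates the
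obstruction.
\end{Rk}

The proof estimates the length of time $T$ during which $u$ stays within $\lambda$ of
a classical solution, in a thin box around a characteristic. Such a box contains a
Euclidean ball of radius about $T\lambda^k$. The goal is therefore to show that $T$
hardly decreases with $\lambda$. After a lifting, the equation is invariant under a
nilpotent group. The $L^1$ contraction shows that, in most boxes, there is almost no
dissipation between $u$ and its translates along the centre. When there is none,
the quantiles of these translates are again solutions. They have bounded variation
along the centre, and this allows an induction on the dimension of the group.

Several tools come from elsewhere. The change of kinetic variable which removes the
force is that of Berthelin and Junca \cite[Section 2]{BJ}; for conservation laws it
is related to the adapted entropies of \cite{AP}. De Giorgi's method was brought to
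conservation laws by Silvestre \cite{Si}. The lifting is due to Rothschild and Stein
\cite{RS}, and our boxes are two-parameter balls like those of Tao and Wright
\cite{TW}. Level sets of a monotone kinetic function are used as entropy solutions
by Brenier \cite{Br}.

Section \ref{s2} removes the force and gives some crude estimates. Section \ref{s3}
contains the main estimate, on a nilpotent group. Theorems \ref{T1} and \ref{T2} are
proved in Section \ref{s4}. Section \ref{s5} deals with the non degeneracy condition
and with optimality.

\section{Kinetic formulation without force term}\label{s2}

Let $L_v$ be a vector field in a variable $y$, smooth in $(y,v)$, acting on
distributions as a derivation. For a bounded function $u$ we set
$$\chi(y,v)=\mathbf 1_{v<u(y)},\qquad m(\cdot,\xi)=-\int_\xi^\infty L_v\chi\,dv .$$
We call $u$ a \emph{solution} for $L_v$ if $m(\cdot,\xi)\ge0$ for all $\xi$, with
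equality when $\xi$ is below the range of $u$. Then $L_v\chi=\partial_vm$, and for
any test function $\phi$,
\begin{equation}\label{cacc}
\langle m(\cdot,\xi),\phi\rangle=-\iint_{v>\xi}\chi\,L_v^*\phi
=-\iint_{v<\xi}(1-\chi)\,L_v^*\phi .
\end{equation}
On any open set, $m$ vanishes for $\xi$ above or below the local range of $u$.
Solutions are stable under bounded $L^1$ convergence, the fields converging in $C^1$.

\subsection{Change of variables}

\begin{Prop}\label{Pforce}
Assume \eqref{Hk}. Near any point of $\Omega$, we can write $u=V(X,\tilde u)$, where
$V$ is smooth and independent of $u$, $\partial_wV>0$, and $\tilde u$ is a solution
for
$$L_w=\partial_wV(X,w)\,\big(\partial_t+a(X,V(X,w))\cdot\nabla_x\big).$$
Moreover, the fields $\partial_w^lL_w$, $0\le l\le k$, span $\R^{d+1}$, uniformly.
\end{Prop}

\begin{proof}
Let $(t_0,x_0)$ be the point. For $w$ in a small neighbourhood of $I$, the method of
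characteristics gives a classical solution $V(\cdot,w)$ of \eqref{eq} near
$(t_0,x_0)$, with $V(t_0,x,w)=w$. At $t=t_0$ we have
$L_w=\partial_t+a(X,w)\cdot\nabla_x$. So, on a small neighbourhood,
$\partial_wV>0$, the spanning property holds, and $\tilde u$ is well defined.

Kruzhkov's inequality \cite{Kr} for the two entropy solutions $u$ and
$V=V(\cdot,\xi)$ reads
$$\partial_t(u-V)_++\dv_x\big[\mathbf 1_{u>V}(A(X,u)-A(X,V))\big]
\le\mathbf 1_{u>V}(g(X,u)-g(X,V)).$$
With $\chi=\mathbf 1_{w<\tilde u}$, this is
$\int_\xi^\infty[\dv_X(\chi L_w)-\chi\,\partial_ug\,\partial_wV]\,dw\le0$.
Differentiating the equation for $V$ in $w$ gives
$\dv_XL_w=\partial_ug\,\partial_wV$. Hence $m(\cdot,\xi)\ge0$. If
$\tilde u\ge\xi$ everywhere, the inequality is the difference of two equations, so it
is an equality.
\end{proof}

After a translation and a dilation in $X$ and in $w$, we may assume that $\tilde u$
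is defined on the Euclidean ball $\BB(0,4)$ and that $|\tilde u|\le1$. The field $L_w$
is then defined for $w$ in an open interval $J\supset[-1,1]$.

\subsection{Compactness and De Giorgi's lemma}

We need these two properties both in $\R^{d+1}$ and on nilpotent groups. Let $G$ be a
stratified group in exponential coordinates, and let $(Y_l)$ be a basis of left
invariant fields of its first layer. Let $Q_\rho$ be the Carnot--Carath\'eodory ball
of radius $\rho$ centred at the identity, and let $\Lambda_T$ be the dilations. A
\emph{zoom} is a change of variables $y\mapsto y_0\Lambda_Ty$ which maps $Q_4$ into
itself.

We consider a set $\mathcal F$ of fields $L_v=\sum b_l(y,v)Y_l$ on $Q_4\times J$ with
the following properties. The fields $L_v$ and $\partial_v$ satisfy H\"ormander's
bracket condition uniformly, at some step $n_0$. The $b_l$ are bounded in $C^{n_1}$,
with $n_1$ large in terms of $n_0$. Finally, $\mathcal F$ is stable under composition
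of the $b_l$ with zooms. The field of Proposition \ref{Pforce} and its zooms form such
a set, with $G=\R^{d+1}$.

The next lemma is an $L^1$ version of H\"ormander's argument \cite{Ho}. Norms without
a subscript are total masses of measures.

\begin{Lemma}\label{Lhyp}
There exists $\kappa>0$ with the following property. Let $L_v\in\mathcal F$ and
$L_vf=\partial_vf_1+f_2$, where $f,f_1,f_2$ are supported in a fixed compact subset of
$Q_4\times J$. Then, for every Euclidean translation $z$ of $(y,v)$,
$$\|f(\cdot+z)-f\|_{L^1}\le C|z|^\kappa\mathcal N,\qquad
\mathcal N=\|f\|_{L^1}+\|\partial_vf\|+\|f_1\|+\|f_2\| .$$
\end{Lemma}

\begin{proof}
Mollification adds to $f_2$ a commutator of mass at most $C\|f\|_{L^1}$. We may
therefore assume that $f$ is smooth. Let $M(\rho)$ be the mean of
$\iint|f(yz,v)-f(y,v)|\,dy\,dv$ over $z\in Q_\rho$. Let $M_e(\rho)$ be the mean of
$\|f(\cdot+z)-f\|_{L^1}$ over $|z|\le\rho$. Denote by $\nu$ the step of $G$. We
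compare two values of $f$ with its mean on a ball containing both points. This gives
$M(\rho')\le CM(\rho)$ for $\rho'\le\rho/2$, and
\begin{equation}\label{mod}
M(c\rho)\le CM_e(\rho)\le CM(C\rho^{1/\nu})+C\rho\|\partial_vf\| .
\end{equation}
These inequalities and the next two are local: the left side may be integrated over a
ball, and the right side over a slightly larger one.

Let $f_\eps$ be a Euclidean mollification of $f$. The commutator of $L_v$ with the
mollification vanishes on constants, so its $L^1$ norm is at most $CM_e(\eps)$.
Integrating $L_vf_\eps$ along the flow, we get for small $|t|$
$$\|f\circ e^{tL_v}-f\|_{L^1}\le CM_e(\eps)+C\eps^{-1}(\|f_1\|+\|f_2\|).$$
The flow of $\partial_v$ changes $f$ by at most $|t|\,\|\partial_vf\|$. The usual proof
of Chow's theorem \cite[Chapter 2]{Mo} provides local maps $E_\zeta$ with two
properties. Each $E_\zeta$ is a product of a bounded number of flows of $L_v$ and
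$\partial_v$, for times $O(|\zeta|^{1/n_0})$. For each $(y,v)$, the map
$\zeta\mapsto E_\zeta(y,v)$ is a $C^1$ chart centred at $(y,v)$, with uniform bounds.
Averaging $\|f\circ E_\zeta-f\|_{L^1}$ over $|\zeta|\le C\sigma$ gives
$$M_e(\sigma)\le CM_e(\eps)+C\eps^{-1}(\|f_1\|+\|f_2\|)
+C\sigma^{1/n_0}\|\partial_vf\| .$$

A zoom of ratio $T$ multiplies $f_1$ and $f_2$ by $T$. We apply the last inequality and
\eqref{mod} after such zooms, and sum over a covering with bounded overlap:
$$M(cT\sigma)\le CM(CT\eps^{1/\nu})+C(\sigma^{1/n_0}+\eps+T/\eps)\mathcal N .$$
Take $\eps=T^{1/2}$ and $\sigma=T^{1/(4\nu)}$. For some $\kappa>0$ and all small
$\rho$, we obtain $M(\rho)\le CM(\rho^{1+\kappa})+C\rho^\kappa\mathcal N$. Since $f$ is
smooth, $C^iM(\rho^{(1+\kappa)^i})\to0$ as $i\to\infty$. Iteration thus gives
$M(\rho)\le C\rho^\kappa\mathcal N$, and \eqref{mod} ends the proof, with a smaller
$\kappa$.
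\end{proof}

\begin{Cor}\label{CDG}
Consider the solutions $u$ on $Q_4$, with $|u|\le1$, for fields in $\mathcal F$.
\begin{enumerate}
\item[(i)] The functions $\chi$ have a local $L^1$ modulus of continuity
$C|z|^\kappa$. The solutions form a relatively compact subset of $L^1(Q_4)$.
\item[(ii)] There is $C$ such that the following holds for every open $O\subset Q_3$
and all $0<\rho,\ell\le1/2$. If $|O\cap\{u>\xi\}|\le(\rho\ell)^C$, then
$u\le\xi+\ell$ at almost every point of $O$ whose Euclidean distance to $\partial O$
exceeds $\rho$. The symmetric statement holds for lower bounds.
\end{enumerate}
\end{Cor}

\begin{proof}
Apply Lemma \ref{Lhyp} to $f=\phi(y)\theta(v)\chi$, for which
$$L_vf=\partial_v(\phi\theta m)-\phi\theta'm+\theta\chi L_v\phi .$$
With \eqref{cacc}, this proves (i). For (ii), we may assume $|\xi|\le1$. Let
$\xi_i=\xi+(1-2^{-i})\ell$. Let $O_i$ be the set of points of $O$ at distance more
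than $(1-2^{-i})\rho$ from $\partial O$, and put $e_i=|O_i\cap\{u>\xi_i\}|$. Choose
$\phi=1$ on $O_{i+1}$, supported halfway between $O_{i+1}$ and $O_i$. Choose
$\theta=0$ below $\xi_i$ and $\theta=1$ above $(\xi_i+\xi_{i+1})/2$. By \eqref{cacc},
$\mathcal N\le C(2^i/\rho\ell)^2e_i$. Sobolev's embedding gives
$\|f\|_{L^q}\le C\mathcal N$ for some $q>1$. Hence
$e_{i+1}\le(2^i/\rho\ell)^Ce_i^q$, and $e_i\to0$ if $e_0$ is as small as stated. For
lower bounds, use $1-\chi$.
\end{proof}

\subsection{A first bound on the oscillation}

Let $R(X,\lambda)$ be the largest radius $\rho\le1$ such that the essential
oscillation of $\tilde u$ on $\BB(X,\rho)$ is at most $\lambda$. This is a
$1$-Lipschitz function of $X$.

\begin{Prop}\label{Pcrude}
There exists $C_0\ge1$ such that, for $\lambda\le1$ and $T>0$,
$$|\{X\in\BB(0,2);\ R(X,\lambda)\le T\}|\le CT\lambda^{-C_0}.$$
\end{Prop}

\begin{proof}
We may assume that $\lambda$ is small. Let $\eps$ be a large power of $\lambda$, and let
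$S\le\eps^{d+6}$. By Fubini's theorem, all centres $X$ outside a set of measure
$CS\eps^{-d-6}$ satisfy $m(\BB(X,4S)\times\R)\le\eps^{d+6}S^d$. Zoom with ratio $S$ at
such a centre. The new measure $m$ has mass at most $\eps^{d+6}$, and the new field is
$b(v)+O(S)$ in $C^1$, where $b(v)$ is its value at the centre.

Let $F$ be the mollification of $\chi$ at scale $\eps$ in $X$ and $\eps^2$ in $v$. It
is nonincreasing in $v$, and $|b(v)\cdot\nabla F|\le C\eps$. By the spanning property
and divided differences, any unit vector is a combination of
$b(v+k\lambda),\dots,b(v+\lambda),b(v)$ with coefficients $O(\lambda^{-k})$. Moving
along these vectors in this order, we get
$$F(X'',v)\ge F(X',v+k\lambda)-C\eps
\qquad\mbox{for }X',X''\in\BB'=\BB(0,\lambda^{k+1}).$$
Corollary \ref{CDG}(i) then gives
$\iint_{\BB'\times\BB'}(|\tilde u(X')-\tilde u(X'')|-k\lambda)_+\le C\eps^\kappa$.
So $\tilde u$ is within $(k+1)\lambda$ of a constant on $\BB'$, except on a set of
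measure $C\eps^\kappa\lambda^{-C}$. By Corollary \ref{CDG}(ii), its oscillation on half
of $\BB'$ is at most $C\lambda$. In the original variables,
$R(X,C\lambda)\ge S\lambda^{k+1}/2$. This proves the claim when $T$ is below a fixed
power of $\lambda$. For larger $T$ it is trivial.
\end{proof}

The rest of the paper replaces $C_0$ by almost $k$, or almost $k+1/2$.

\section{Case of a nilpotent group}\label{s3}

\subsection{Models and cells}

A \emph{model} is a finite dimensional bigraded Lie algebra
$\g=\bigoplus_{r\ge1,j\ge0}\g_{r,j}$, generated by nonzero elements
$Y_l\in\g_{1,l}$, $0\le l\le l_0$, together with a derivation $D$ such that
$DY_l=Y_{l+1}$. Here $Y_l=0$ for $l>l_0$. We have $\g=\R Y_0\oplus\g'$, where
$\g'=\bigoplus_{j\ge1}\g_{r,j}$ is an ideal. The associated group $G$ is stratified by
$r$, and we view $\g$ as its left invariant fields. For $W\in\g$, set $W^v=e^{vD}W$.
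On $G\times\R$,
$$[\partial_v,W^v]=(DW)^v,\qquad [W_1^v,W_2^v]=[W_1,W_2]^v .$$
We denote by $\cS$ the set of solutions $u$ on $Q_4$, with $|u|\le1$, for
$L_v=Y_0^v=\sum v^lY_l/l!$. We shall also meet perturbed fields
\begin{equation}\label{pert}
L_v=Y_0^v+\sum_{l\le k}\gamma_l(y,v)Y_l^v .
\end{equation}
Let $[\gamma]$ be the supremum on $Q_4\times\R$ of the $\gamma_l$ and their derivatives
along $\partial_v$ and $Y_0^v$, up to a large fixed order. For some $\eta_0>0$,
Corollary \ref{CDG} applies to the fields with $[\gamma]\le\eta_0$. In particular,
$\cS$ is compact.

Let $\Lambda_{T,\lambda}$ be the automorphism equal to $T^r\lambda^j$ on $\g_{r,j}$. A
\emph{cell} $B$ has a centre $y_B$, a level $v_B$, a size $T\le1$ and an amplitude
$\lambda\le1$. The function $u$ \emph{in the frame of} $B$ is
$$u_B(y)=\lambda^{-1}\big(u(y_B\cdot e^{v_BD}\Lambda_{T,\lambda}y)-v_B\big).$$
This change of variables, with $v\mapsto v_B+\lambda v$, sends $W^v$ to
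$T^r\lambda^jW^v$ for $W\in\g_{r,j}$. It therefore preserves solutions for $Y_0^v$.
For \eqref{pert}, it multiplies $[\gamma]$ by at most $\lambda^{-k}$.

Let $\dd_{v,\lambda}$ be the Carnot--Carath\'eodory distance with orthonormal frame
$(\lambda^lY_l^v)_l$. The change of variables maps $Q_\rho$ onto the
$\dd_{v_B,\lambda}$-ball of centre $y_B$ and radius $\rho T$. We denote this ball by
$\rho B$, and we write $B$ for $1B$. Expanding $Y_l^{v'}$ on the $Y_i^v$ gives
\begin{equation}\label{comp}
\dd_{v,\lambda}\le C_K\,\dd_{v',\lambda'}\qquad
\mbox{if }\lambda'\le K\lambda\mbox{ and }|v-v'|\le K\lambda .
\end{equation}
The cell $B$ is \emph{admissible} for $u$ if $4B\subset Q_4$ and $|u_B|\le1$ on $Q_4$.

For each dyadic pair $(\lambda,T)$ and each $v\in\frac\lambda2\mathbb Z$, fix a maximal
$T$-separated set for $\dd_{v,\lambda}$. The cells with these centres and parameters
are called \emph{standard}. Those with given $(\lambda,T,v)$ cover $G$, and any fixed
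dilates of them have bounded overlap. The admissible ones with given $(\lambda,T)$
also have bounded overlap, since their level is within $\lambda$ of $u$.

Fix $c_0>0$ such that $c_0\dd_{0,1}\le\dd_{v,\lambda}$ whenever $|v|\le2$ and
$\lambda\le1$. For a Lebesgue point $y\in Q_3$ of $u$, let $\tau_u(y,\lambda)$ be the
largest $T\le c_0$ such that $|u-u(y)|\le\lambda$ almost everywhere on the
$\dd_{u(y),\lambda}$-ball of centre $y$ and radius $T$. We have
\begin{equation}\label{eng}
\left.\begin{array}{c}|u(y)-u(y')|\le K\lambda\\[1mm]
\dd_{u(y),\lambda}(y,y')\le KS,\quad\tau_u(y,\lambda)\le KS\end{array}\right\}
\ \Longrightarrow\ \tau_u(y',\lambda/2)\le C_KS .
\end{equation}
Otherwise, by \eqref{comp}, the ball attached to $y'$ would contain the ball of radius
$2KS\le c_0$ around $y$, and $|u-u(y)|\le\lambda$ would hold there.

We say that a class $\cZ\subset\cS$ has \emph{loss} $\beta_0\ge0$ if, for all $0<p<1$
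and $\beta>\beta_0$, there is $C$ such that
$$N_u(\lambda,T):=|\{y\in Q_3;\ \tau_u(y,\lambda)\le T\}|\le CT^p\lambda^{-\beta}
\qquad(u\in\cZ,\ \lambda\le1,\ T>0).$$
If the class is stable under zooms, it is enough to prove this on any smaller ball
than $Q_3$, by a finite covering. Here is the main estimate.

\begin{Prop}\label{Pmodel}
In every model, $\cS$ has loss $1/2$. If $\g'$ is abelian, $\cS$ has loss $0$.
\end{Prop}

We shall argue by induction on $\dim\g$, using the following observation.

\begin{Rk}\label{rkq}
Let $\mathfrak n\subset\g'$ be a bigraded ideal stable under $D$. Then
$\g/\mathfrak n$ is a model. A solution annihilated by $\mathfrak n$ descends, on small
balls, to a solution of this model. Balls project onto balls, and the Haar measure of
a bounded set projects to a measure with bounded density. Hence, if the quotient model
has loss $\beta_0$, so has the class of solutions annihilated by $\mathfrak n$.
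\end{Rk}

\subsection{Reduction to a smaller class}

Let $\cZ\subset\cS$ and $\eta>0$. Fix a small dyadic $c_1$, so that $5B\subset Q_2$
for every cell of size at most $c_1$ and level $|v_B|\le2$ which meets $Q_1$. A
standard cell of this kind is \emph{defective} if it is admissible and the
$L^1(Q_4)$ distance from $u_B$ to $\cZ$ is at least $\eta$. Let $\cV_u(\lambda,T)$ be
the sum of the volumes of the defective cells of amplitude $\lambda$ and size $T$.

\begin{Lemma}\label{Lred}
Assume that $\cZ$ has loss $\beta_0$. Let $0<p<1$ and $\beta>\beta_0$. There exist
$\eta>0$ and $C$ such that
$$|\{y\in Q_1;\ \tau_u(y,\lambda)\le T\}|\le CT^p\lambda^{-\beta}
\Big(1+\sum_{\mu>\lambda/2}\ \sum_S S^{-p}\mu^\beta\,\cV_u(\mu,S)\Big)$$
for all $\lambda\le1$, $T>0$, and every solution $u$ on $Q_4$ for \eqref{pert} with
$|u|\le1$ and $[\gamma]\le\eta_0(\lambda/2)^k$. The sums are over dyadic numbers.
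\end{Lemma}

\begin{proof}
Give a cell $B$ of size $S$ and amplitude $\mu$ the weight $|B|S^{-p}\mu^\beta$. Fix
$p<p'<1$ and $\beta_0<\beta'<\beta$. We shall choose small dyadic numbers $\delta$ and
$T_1$, and then $\eta$, in this order. In the first two steps, $B$ is an admissible
standard cell of amplitude greater than $\lambda/2$, and we work in its frame. We
write $u'=u_B$ and assume that $\|u'-z\|_{L^1}<\eta$ for some $z\in\cZ$.

\smallskip\noindent\underline{Step 1, transfer from $z$ to $u'$.}
For $\eta$ small enough, and with $C$ independent of $\delta$ and $T_1$,
\begin{equation}\label{st1}
|\{y\in Q_2;\ \tau_{u'}(y,\delta/8)\le S\}|\le CS^{p'}\delta^{-\beta'}
\qquad\mbox{for }S\ge T_1 .
\end{equation}
Indeed, the set $\{|u'-z|>\delta/32\}$ has measure at most $32\eta/\delta\le T_1$. Take
$y$ outside it, with $\tau_z(y,\delta/32)>CS$. On the corresponding ball of radius
$CS$, we have $|u'-z(y)|\le\delta/16$ except on a set of measure $32\eta/\delta$. By
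Corollary \ref{CDG}(ii), $|u'-z(y)|\le3\delta/32$ on half of this ball. With
\eqref{comp}, this gives $\tau_{u'}(y,\delta/8)>S$. The bound on $N_z$ now yields
\eqref{st1}.

\smallskip\noindent\underline{Step 2, the children of $B$.}
To each Lebesgue point $y\in Q_1$ we attach a standard cell containing it, called a
child of $B$. Its parameters are given in the frame of $B$.

Suppose that $\tau=\tau_{u'}(y,\delta/4)\ge T_1$. We take amplitude $\delta$, a level
within $\delta/4$ of $u'(y)$, and the largest dyadic size $S\le c\tau$. For $c$ small,
this cell is admissible by \eqref{comp}. By \eqref{eng},
$\tau_{u'}(\cdot,\delta/8)\le CS$ on it. By \eqref{st1} and bounded overlap, these
children have total weight at most
$C\sum_SS^{p'-p}\delta^{\beta-\beta'}\le C\delta^{\beta-\beta'}$.

Suppose that $\tau<T_1$. We keep the amplitude and the level of $B$, and take size
$T_1$. This cell is admissible, and $\tau_{u'}(\cdot,\delta/8)\le C_\delta T_1$ on it
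by \eqref{eng}. These children have total weight at most $C_\delta T_1^{p'-p}$.

We choose $\delta$, then $T_1$, so that all the children together have at most half
the weight of $B$.

\smallskip\noindent\underline{Step 3, iteration.}
The children of a defective cell are the standard cells of half its size, with the
same amplitude and level, which meet it. They are admissible, and their total weight is
at most $C$ times its weight.

Start with the standard cells of amplitude $1$, level $0$ and size $c_1$ which meet
$Q_1$. Whenever a cell has amplitude greater than $\lambda/2$ and size greater than
$KT$, add those of its children which meet $Q_1$. Here $K$ is a large constant. We
obtain a finite set of cells, all of amplitude greater than $\delta\lambda/2$. Let
$\Sigma$ be its total weight, each cell being counted once. Let $\Sigma'$ be the double
sum in the statement. Then $\Sigma\le C+\Sigma/2+C\Sigma'$, so
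$\Sigma\le C(1+\Sigma')$.

The cells which were not subdivided cover almost all of $Q_1$. If such a cell has size
greater than $KT$, its amplitude lies between $\delta\lambda/2$ and $\lambda/2$. By
\eqref{comp}, $\tau_u(\cdot,\lambda)>T$ on it, provided $K=K(\delta)$ is large. The
cells of size at most $KT$ have total volume at most
$(KT)^p(\delta\lambda/2)^{-\beta}\Sigma$.
\end{proof}

We bound $\cV_u$ by compactness. Let $\cE\ge0$ be a lower semicontinuous functional on
a closed subclass of $\cS$, which vanishes only at elements of $\cZ$. If $u_B$ belongs
to this subclass and $B$ is defective, then $\cE(u_B)\ge c_\eta>0$.

For instance, take $\cE(u)=|W^v\chi|(Q_4\times\R)$, where $W\in\g_{r,j}$ and $j\ge1$.
Scaling gives $|B|\,\cE(u_B)=|Q_1|\,T^r\lambda^{j-1}|W^v\chi|(4B\times\R)$. Since
$T^r\lambda^{j-1}\le T$, this choice leads to
\begin{equation}\label{count}
\cV_u(\lambda,T)\le C_\eta\,T\,|W^v\chi|(Q_2\times\R).
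\end{equation}

\subsection{Solutions without entropy dissipation}

\begin{Lemma}\label{Lfree}
The class of $u\in\cS$ with $m=0$ has loss $0$.
\end{Lemma}

\begin{proof}
For a bigraded subalgebra $\h$ containing $Y_0$, let $\cZ_\h$ be the class of $u\in\cS$
such that $W^v\chi=0$ for all $W\in\h$. It is closed, and stable under $u\mapsto u_B$
for admissible $B$. We show that $\cZ_\h$ has loss $0$, by descending induction on
$\dim\h$. The case $\h=\R Y_0$ is the lemma.

If $\h=\g$, then $u$ is constant. Otherwise $\h$ is not stable under $D$, so there is a
homogeneous $W\in\h$ with $DW\notin\h$. The flow $e^{sW^v}$ preserves the Lebesgue
measure and $\chi$, and $\partial_v\chi$ is a measure of mass $|Q_4|$. The pull-back of
$\partial_v$ by this flow is a polynomial in $s$, namely
$\partial_v-s(DW)^v+\cdots$. For small $|s|$, it thus maps $\chi$ to a measure of bounded
mass on $Q_2\times\R$. By Lagrange interpolation in $s$,
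$|(DW)^v\chi|(Q_2\times\R)\le C$.

Let $\h_1$ be generated by $\h$ and $DW$. Apply Lemma \ref{Lred} with $\cZ=\cZ_{\h_1}$.
By \eqref{count}, $\cV_u(\lambda,T)\le C_\eta T$. So the double sum is bounded for all
$p<1$ and $\beta>0$.
\end{proof}

\subsection{Translations along the centre}

For two solutions for $Y_0^v$, define their mutual dissipation
$$\cK(u_1,u_2)=-\int Y_0^v|\chi_1-\chi_2|\,dv .$$

\begin{Lemma}\label{Llat}
We have $\cK(u_1,u_2)\ge0$. If $\cK$ vanishes on all pairs of a finite family of
solutions, then every function obtained from this family by taking maxima and minima is
a solution.
\end{Lemma}

\begin{proof}
We use Kruzhkov's doubling of variables. Fix $\xi$ and put
$q_l(a_1,a_2)=\int_\xi^{\max(a_1,a_2,\xi)}v^l/l!\,dv$. For a constant $a_2$,
$$\sum_lY_l\,q_l(u_1,a_2)=-m_1(\cdot,\max(a_2,\xi))\le0,$$
and the same holds with the roles exchanged. Add the two inequalities for
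$q_l(u_1(y),u_2(y'))$, and test against $\phi(y)\rho_\eps(yy'^{-1})$, where $\rho_\eps$
is an approximate identity. The sum of $Y_l$ acting on $y$ and $Y_l$ acting on $y'$
annihilates $\rho_\eps(yy'^{-1})$. In the limit, we find that the distribution
$m(\cdot,\xi)$ of $\max(u_1,u_2)$ is nonnegative. For very negative $\xi$ it equals
$\cK(u_1,u_2)/2$. Thus $\cK\ge0$, and the maximum is a solution if $\cK=0$. The same
holds for the minimum, by symmetry. In that case, for a third solution $u_3$,
$$\cK(\max(u_1,u_2),u_3)+\cK(\min(u_1,u_2),u_3)=\cK(u_1,u_3)+\cK(u_2,u_3),$$
and all terms are nonnegative. So the hypothesis is preserved when we add the maximum
and the minimum of two members to the family.
\end{proof}

Let now $Z\in\g_{r,j}$, $j\ge1$, be a nonzero central element with $DZ=0$. We normalize
it so that $\exp(hZ)\in Q_{1/4}$ for $|h|\le1$. The translates $u^h(y)=u(y\exp hZ)$
are solutions. Let $\cS_Z$ be the class of $u\in\cS$ such that $\cK(u,u^h)=0$, on the
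common domain, for all $|h|\le1$.

\begin{Prop}\label{Pquant}
If the model $\g/\R Z$ has loss $\beta_0$, then $\cS_Z$ has loss $\beta_0$.
\end{Prop}

\begin{proof}
After a zoom, we may assume that $u$ is defined and has the property of $\cS_Z$ on
$Q_8$. Fix $p<p'<1$ and $\beta>\beta'>\beta_0$.

\smallskip\noindent\underline{Step 1, quantiles.}
Let $h$ be a random variable with a smooth density supported in $[-1/2,1/2]$. On $Q_4$,
set $F(y,v)=\mathbb P(u^h(y)>v)$. For $0<\theta<1$, the function
$\chi_\theta=\mathbf 1_{F>\theta}$ is the kinetic function of a quantile $w_\theta(y)$.
The $w_\theta$ are ordered, and the law of $w_\theta(y)$ under $d\theta$ is the law of
$u^h(y)$.

For almost every $\theta$, $w_\theta$ belongs to $\cS$. Indeed, by Lemma \ref{Llat},
the order statistics of finitely many independent copies of $u^h$ are solutions. By the
law of large numbers, suitable ones converge to $w_\theta$ in $L^1$ whenever
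$\{F=\theta\}$ is a null set. Since $m$ is linear in $\chi$, the dissipation measures
satisfy
\begin{equation}\label{sup}
\mathbb E\,m_{u^h}=\int_0^1m_\theta\,d\theta .
\end{equation}
The derivative $ZF$ is bounded, and vanishes for $|v|>1$. The coarea formula on the
orbits of $Z$ gives $\int_0^1|Z\chi_\theta|(Q_4\times\R)\,d\theta\le C$. Apply Lemma
\ref{Lred} to finitely many zooms of $w_\theta$, with $\cZ$ the class of solutions
annihilated by $Z$. Remark \ref{rkq} and \eqref{count} give
\begin{equation}\label{Nth}
\int_0^1N_{w_\theta}(\lambda,T)\,d\theta\le CT^{p'}\lambda^{-\beta'} .
\end{equation}

\smallskip\noindent\underline{Step 2, the probability that a cell is defective.}
From now on, $\cZ$ is the class $\{m=0\}$. Let $B$ be a standard cell of amplitude
$\lambda$, size $T\le c_1$ and level $|v_B|\le2$ which meets $Q_1$. Let $\pi(B)$ be the
probability that $B$ is defective for $u^h$. By \eqref{comp}, there is $C_1$ such that
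any $\dd_{v,\lambda}$-ball of radius $C_1T$, with centre in $5B$ and
$|v-v_B|\le2\lambda$, contains $11B$. We set
\begin{gather*}
\mu_\theta(B)=T\lambda^{-2}\,m_\theta(4B\times[v_B-\lambda,v_B+\lambda]),\\
E_\theta(B)=\{y\in5B;\ |w_\theta(y)-v_B|\le2\lambda\},\qquad
E'_\theta(B)=\{y\in E_\theta(B);\ \tau_{w_\theta}(y,\lambda)\le C_1T\},
\end{gather*}
where only Lebesgue points are considered. We claim that
\begin{equation}\label{pi}
\pi(B)|B|\le C\int_0^1\Big(|E'_\theta(B)|
+\mu_\theta(B)\mathbf 1_{E_\theta(B)\ne E'_\theta(B)}\Big)d\theta .
\end{equation}
There are two bounds for the left side. Since defective cells are admissible,
$$\pi(B)|B|\le\int_0^1|\{y\in5B;\ |w_\theta(y)-v_B|\le\lambda\}|\,d\theta .$$
By compactness, with $\cE(u)=m(Q_4\times\R)$, and by \eqref{sup},
$$\pi(B)|B|\le C_\eta\int_0^1\mu_\theta(B)\,d\theta .$$
If all the sets in the first bound are contained in $E'_\theta(B)$, then \eqref{pi}
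follows. Otherwise, some $w_{\theta_0}$ stays within $2\lambda$ of $v_B$ on the whole of
$5B$. As the quantiles are ordered, each $w_\theta$ then satisfies either
$w_\theta\ge v_B-2\lambda$ on $5B$, or $w_\theta\le v_B+2\lambda$ on $5B$. We use
\eqref{cacc} in the frame of $B$, with $1-\chi$ in the first case and $\chi$ in the
second. This gives $\mu_\theta(B)\le C|E_\theta(B)|$, and the second bound yields
\eqref{pi}.

\smallskip\noindent\underline{Step 3, summation.}
Fix $\lambda$, $T$ and $\theta$. By bounded overlap,
$\sum_B|E'_\theta(B)|\le CN_{w_\theta}(\lambda,C_1T)$.

Suppose that $y\in E_\theta(B)\setminus E'_\theta(B)$. Let $S\ge T$ be the largest dyadic
number with $C_1S\le\tau_{w_\theta}(y,\lambda)$. Let $B^*$ be a standard cell of size
$S$ containing $y$, with the amplitude and the level of $B$. Then $4B\subset10B^*$,
and $|w_\theta-v_B|\le3\lambda$ on $11B^*$. By \eqref{cacc} in the frame of $B^*$,
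$$m_\theta(10B^*\times\R)\le C\lambda^2|B^*|/S .$$
So the cells $B$ attached to a given $B^*$ satisfy
$\sum\mu_\theta(B)\le C(T/S)|B^*|$. By \eqref{eng},
$\tau_{w_\theta}(\cdot,\lambda/2)\le CS$ on $B^*$. The cells $B^*$ of size $S$ thus have
total volume at most $CN_{w_\theta}(\lambda/2,CS)$. From \eqref{Nth} and \eqref{pi}, we
deduce
$$\mathbb E\,\cV_{u^h}(\lambda,T)\le C\sum_{S\ge T}\frac TS\,S^{p'}\lambda^{-\beta'}
\le CT^{p'}\lambda^{-\beta'} .$$
Hence there is a value of $h$ for which
$\sum_{\mu,S}S^{-p}\mu^\beta\cV_{u^h}(\mu,S)\le C$. Lemmas \ref{Lred} and \ref{Lfree}
give the required bound for $u^h$ on $Q_1$, and so for $u$ on $Q_{1/2}$.
\end{proof}

The $L^1$ contraction now reduces $\cS$ to $\cS_Z$.

\begin{Lemma}\label{Lbud}
Assume that $\g/\R Z$ has loss $\beta_0$. Assume that, for some $0\le\sigma\le1/j$,
\begin{equation}\label{omega}
\|u^h-u\|_{L^1(Q_3)}\le C|h|^\sigma\qquad(u\in\cS,\ |h|\le1).
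\end{equation}
Then $\cS$ has loss $\max\big(\beta_0,\frac{1-j\sigma}{1+r\sigma}\big)$.
\end{Lemma}

\begin{proof}
Take $\cZ=\cS_Z$ and $\cE(u)=\int_{-1}^1\|\cK(u,u^h)\|\,dh$. This functional is lower
semicontinuous by Fatou's lemma. It vanishes only on $\cS_Z$, by continuity in $h$.
With $H=T^r\lambda^j$, scaling gives
$$|B|\,\cE(u_B)\le\frac{CT}{\lambda H}\int_{-H}^H\cK(u,u^h)(4B)\,dh .$$
Since $\cK(u,u^h)\ge0$, testing it against a cut-off function gives
$\cK(u,u^h)(Q_2)\le C\|u^h-u\|_{L^1(Q_3)}$. We also have $\cV_u\le C$ by bounded overlap.
Therefore
$$\cV_u(\lambda,T)\le C\min\big(1,T^{1+r\sigma}\lambda^{j\sigma-1}\big)
\le CT\lambda^{-(1-j\sigma)/(1+r\sigma)} .$$
We conclude by Lemma \ref{Lred} and Proposition \ref{Pquant}.
\end{proof}

\begin{Lemma}\label{Linc}
Assume that $\cS$ has loss $\beta_1$. Let $W\in\g_{r,j}$, with $j\ge1$ and $DW=0$. For
small $|h|$ and every $\sigma<1/\max(r,j+r\beta_1)$,
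$$\|u(\cdot\exp hW)-u\|_{L^1(Q_3)}\le C|h|^\sigma\qquad(u\in\cS).$$
\end{Lemma}

\begin{proof}
Since $W^v=W$, we have $\dd_{v,\lambda}(y,y\exp hW)\le C(|h|\lambda^{-j})^{1/r}$ for
all $v$. So the increment exceeds $\lambda$ on a set of measure at most
$C\min(1,|h|^{p/r}\lambda^{-jp/r-\beta})$. Integrate in $\lambda$, with $p$ close to $1$
and $\beta$ close to $\beta_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmodel}]
If $\g=\R Y_0$, solutions are constant. Otherwise, we argue by induction on $\dim\g$.

\smallskip\noindent\underline{General case.}
Take a nonzero $Z\in\g_{r,j}$ with $r+j$ maximal. It is central, $DZ=0$ and $j\ge1$.
The quotient has loss $1/2$. By Lemma \ref{Lbud} with $\sigma=0$, $\cS$ has loss $1$. By
Lemma \ref{Linc}, \eqref{omega} then holds for all $\sigma<1/(j+r)$. As $\sigma$ tends to
this value,
$$\frac{1-j\sigma}{1+r\sigma}\longrightarrow\frac r{j+2r}<\frac12 .$$
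A second use of Lemma \ref{Lbud} gives loss $1/2$.

\smallskip\noindent\underline{Case where $\g'$ is abelian.}
Let $j=l_0$, and let $Z$ be a multiple of the last nonzero element
$(\ad Y_0)^{r-1}Y_j$. It is central, and $DZ=DY_j=0$. The quotient has loss $0$. As
above, $\cS$ has loss $1$. Assume that it has loss $\beta_1>0$, and let
$\sigma<1/(j+\beta_1)$. Lemma \ref{Linc} bounds the increments along $Y_j$ by
$C|h|^\sigma$. We now transfer this bound to $Z$.

Let $t:G\to\R$ be the homomorphism with $Y_0t=1$ and kernel $\exp\g'$. Put
$W_s=e^{s\ad Y_0}Y_j$. Since $\g'$ is abelian, $y\exp(hY_j)=\exp(hW_s)y$ on the slice
$\{t=s\}$. Left translates of $u$ are solutions. As $Y_0^vt=1$, the inequality
$\cK\ge0$ is the usual local $L^1$ contraction in the time $t$, with a finite speed of
propagation. So there are small $c,c'>0$ such that, for each small $h$ and almost every
$s\in[-3c,-c]$,
$$\|u(\exp(hW_s)\,\cdot)-u\|_{L^1(Q_{2c'})}
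\le C\int_{Q_3\cap\{t=s\}}|u(\cdot\exp hY_j)-u| .$$
The integral of the right side in $s$ is at most $C|h|^\sigma$. Now $W_s$ is a polynomial
of degree $r-1$ in $s$, whose leading coefficient is a multiple of $Z$. Taking a finite
difference, we get $Z=\sum_{i<r}\zeta_iW_{s+ic/r}$, with $\zeta_i$ independent of $s$.
The $W_s$ commute. The triangle inequality and an average over $s\in[-3c,-2c]$ give
$\|u^h-u\|_{L^1(Q_{c'})}\le C|h|^\sigma$. By zooms, \eqref{omega} follows.

As $\sigma\to1/(j+\beta_1)$, the quotient $(1-j\sigma)/(1+r\sigma)$ tends to
$\beta_1/(j+r+\beta_1)<\beta_1/2$. By Lemma \ref{Lbud}, $\cS$ has loss $\beta_1/2$.
Repeating the argument gives loss $0$.
\end{proof}

\section{Theorems for a general flux}\label{s4}

We return to the function $\tilde u$ of Proposition \ref{Pforce}. Set $\beta_0=0$ if
$d\le2$, and $\beta_0=1/2$ otherwise. Fix $0<p<1$, $\beta>\beta_0$ and $0<\eps<1$. Let
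$h>0$ be small; it will be the length of an increment. We put
$$\lambda_0=h^\eps,\qquad\mbox{and fix an integer }n\ge1+dk/\eps .$$
Thus $\lambda_0^n\le\lambda_0h^{dk}$. Constants may depend on $p,\beta,\eps$, but not on
$h$ or $u$.

\subsection{Lifting}

Let $\g$ be the free nilpotent Lie algebra of step $n$ with generators
$Y_0,\dots,Y_n$. It is a model. Suppose that $|\tilde u-w_0|\le\lambda_0$ on
$\BB(X_0,C\rho)$, where $\rho\le\lambda_0$ and $C$ is large. Let $\Pi$ be the linear map
which sends each bracket of length at most $n$ of the $Y_l$ to the same bracket of the
fields $\lambda_0^l\,\partial_w^lL_w|_{w=w_0}$. Define $\Phi:Q_4\to\R^{d+1}$ and $U$ by
$$X_0+\rho\,\Phi(\exp W)=e^{\Pi(\Lambda_\rho W)}X_0,\qquad
U(y)=\lambda_0^{-1}\big(\tilde u(X_0+\rho\Phi(y))-w_0\big).$$

All the following estimates hold with any fixed number of derivatives. The map $\Phi$ is
bounded. By Taylor's formula, it is a polynomial of bounded degree up to $O(\rho^n)$.
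The Campbell--Hausdorff formula shows that the composition of the flows
$e^{\Pi(\Lambda_\rho W)}$ follows the group law of $G$ up to $O(\rho^{n+1})$, as in
\cite{RS}. Differentiating, we get for $W\in\g_{r,j}$
\begin{equation}\label{lift}
d\Phi(W)=\widehat W\circ\Phi+O(\lambda_0^n),\qquad
\widehat W=\rho^{r-1}\,\Pi(W)(X_0+\rho\,\cdot)=O(\lambda_0^j).
\end{equation}
In particular, for $|v|\le3$ and $l\le k$, the vector $\lambda_0^{-l}d\Phi(Y_l^v)$ equals
$\partial_w^lL_w|_{w=w_0}+O(\lambda_0)$. These vectors span $\R^{d+1}$ uniformly, so
$\Phi$ is a submersion. This has two consequences.

First, $d\Phi(Y_0^v)$ differs from $L_{w_0+\lambda_0v}(X_0+\rho\Phi)$ by $O(\lambda_0^n)$.
We express the difference on the $d\Phi(Y_l^v)$, $l\le k$, and cut off the coefficients
for $|v|\ge2$. We obtain a field \eqref{pert} which projects exactly onto
$L_{w_0+\lambda_0v}$ for $|v|\le2$. The pull-back of a nonnegative distribution by a
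submersion is nonnegative. Hence
\begin{equation}\label{U}
U\mbox{ is a solution for \eqref{pert}},\qquad|U|\le1,\qquad
[\gamma]\le C\lambda_0^{n-k}.
\end{equation}

Second, straight segments can be lifted along the fields $\lambda^lY_l^v$, $l\le k$. For
$y\in Q_1$, $|v|\le1$ and $T\le c_0$, this gives
\begin{equation}\label{ball}
\Phi\big(\{y';\ \dd_{v,\lambda}(y,y')<T\}\big)\supset
\BB\big(\Phi(y),\,cT(\lambda\lambda_0)^k\big).
\end{equation}

\begin{Prop}\label{PU}
For $h$ small, $h/(2\lambda_0)\le\lambda\le1$ and $T>0$,
$$|\{y\in Q_1;\ \tau_U(y,\lambda)\le T\}|\le C\lambda_0^{-1}T^p\lambda^{-\beta}.$$
\end{Prop}

We shall use Lemma \ref{Lred}. Only cells of amplitude at least $h/(4\lambda_0)$ occur in
it. By \eqref{U}, the perturbation in the frame of such a cell is
$O(\lambda_0^nh^{-k})=O(\lambda_0)$.

\begin{proof}[Proof for $d\ge3$]
Take $\cZ=\cS$, which has loss $1/2$. By Corollary \ref{CDG}(i), the distance from $U_B$
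to $\cS$ tends to $0$ with $h$, uniformly over these admissible cells. For small $h$,
none of them is defective.
\end{proof}

\subsection{One and two space dimensions}

\begin{proof}[Proof of Proposition \ref{PU} for $d\le2$]
Let $\cZ$ be the class of $u\in\cS$ annihilated by $[\g',\g']$. It has loss $0$, by
Proposition \ref{Pmodel} and Remark \ref{rkq}. It is enough to show that
$\cV_U(\lambda,T)\le CT/\lambda_0$ for $\lambda\ge h/(4\lambda_0)$.

\smallskip\noindent\underline{Step 1, exceptional cells.}
Let $\omega$ be the pull-back by $\Phi$ of the volume form of $\R^{d+1}$. Fix a
homogeneous basis of $\g'$. For a level $|v|\le2$ and basis elements $W_1,\dots,W_d$,
the function $\omega(Y_0^v,W_1^v,\dots,W_d^v)$ is, up to $O(\lambda_0^n)$, a polynomial
$P(y)$ of bounded degree. Call a cell $B$ of level $v$ \emph{exceptional} if, for one of
these polynomials and one basis element $W$,
$$T\lambda\sup_{4B}|W^vP|>\lambda_0\sup_{4B}|P| .$$
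In the frame of $B$, $W^vP$ is a polynomial of bounded degree. It is thus comparable to
its supremum on a fixed proportion of $4B$. On that part,
$|\nabla P|>c\lambda_0|P|/(T\lambda)$.

On a line, $|P'/P|$ is at most the degree divided by the distance to the complex roots.
Hence $|\{y\in Q_2;\ |\nabla P|>K|P|\}|\le C/K$. The exceptional standard cells with
given $(\lambda,T,v)$ and $4B\subset Q_2$ therefore have total volume at most
$CT\lambda/\lambda_0$. There are $O(1/\lambda)$ levels, which gives $CT/\lambda_0$ in
all.

\smallskip\noindent\underline{Step 2, the other cells are not defective.}
Take a sequence $h\to0$ and admissible cells $B$ which are not exceptional. Along a
subsequence, $U_B\to u_\infty\in\cS$. We must show that $u_\infty\in\cZ$.

Write $\omega$ in the frame of $B$. Let $\Delta_B$ be the largest of the suprema on $Q_4$
of its components $|\omega(Y_0,W_1,\dots,W_d)|$. By the spanning property,
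$\Delta_B\ge cT^{d+1}h^{dk}$. Put $\omega_B=\omega/\Delta_B$. An error
$O(\lambda_0^n)$ on a $(d+1)$-form becomes $O(T^{d+1}\lambda_0^n)$ in this frame, and so
$O(\lambda_0)$ after division by $\Delta_B$.

Let $\Phi_0$ be the time component of $\Phi$, so that $d\Phi_0\wedge\omega=0$. In the
frame of $B$, \eqref{lift} gives $Y_0\Phi_0\ge cT$, and $|W\Phi_0|\le CT\lambda_0$ for
$W$ in the basis of $\g'$. Hence $\omega_B=O(\lambda_0)$ on $(d+1)$-tuples of this basis.
All the components of $\omega_B$ are thus bounded, and close in $C^1$ to polynomials of
bounded degree. Along a subsequence, $\omega_B$ converges in $C^1$ to a nonzero polynomial
form $\omega_\infty$. Write
$\Delta(W_1,\dots,W_d)=\omega_\infty(Y_0,W_1,\dots,W_d)$. For $W\in\g'$, we have the
following properties.
\begin{enumerate}
\item[(a)] $\omega_\infty$ vanishes on $(d+1)$-tuples from $\g'$.
\item[(b)] $W[\Delta(W_1,\dots,W_d)]=0$, because the cells are not exceptional.
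\item[(c)] The Lie derivative $\mathcal L_W\omega_\infty$ vanishes. Indeed, \eqref{lift}
gives $\mathcal L_W\omega=(\dv\widehat W)\circ\Phi\ \omega+O(\lambda_0^n)$ in the
original frame, and $\dv\widehat W=O(\lambda_0)$.
\item[(d)] $du_\infty\wedge\omega_\infty=0$, because $U$ is a function of $\Phi$.
\end{enumerate}
Evaluate (c) on $(Y_0,W_1,\dots,W_d)$. Since $[W,Y_0]\in\g'$, (a) and (b) give
\begin{equation}\label{inv}
\sum_{i=1}^d\Delta(W_1,\dots,[W,W_i],\dots,W_d)=0 .
\end{equation}
For $d=1$, this says that $\Delta([W,W_1])=0$. For $d=2$, it says that
$\Delta([W,W_1],W_2)$ is symmetric in $(W_1,W_2)$. This trilinear expression is also
antisymmetric in $(W,W_1)$, so it is zero.

In both cases, by (a), $\omega_\infty$ vanishes as soon as one of its arguments $W'$
belongs to $[\g',\g']$. Evaluating (d) on $(W',Y_0,W_1,\dots,W_d)$ then gives
$\Delta\,W'u_\infty=0$, where $\Delta=\Delta(W_1,\dots,W_d)$. Choose the $W_i$ so that the
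polynomial $\Delta$ is not zero. By (b), both $\Delta$ and $\Delta u_\infty$ are invariant
under the flow of $W'$. Hence $W'u_\infty=0$.
\end{proof}

\begin{Rk}\label{rkcomm}
The restriction $d\le2$ is used only to deduce from \eqref{inv} that brackets lie in the
kernel of $\omega_\infty$. For $d=3$, the volume form of the Heisenberg algebra satisfies
\eqref{inv}, and the deduction fails. If $A=A(t,u)$ and $g=0$, then $V=w$ and $\Pi$
vanishes on $[\g',\g']$. The property then follows directly from \eqref{lift}, so the
conclusion of Theorem \ref{T1} holds for such laws in every dimension.
\end{Rk}

\subsection{Sobolev estimates}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
For $h\le\ell\le2$, let $E=\{X\in\BB(0,1);\ R(X,\ell)<h\}$. We show that
\begin{equation}\label{final}
|E|\le C\lambda_0^{-C_0-1}h^p\ell^{-k-\beta}.
\end{equation}
For $\ell\ge\lambda_0$, this follows from Proposition \ref{Pcrude}. Let $\ell<\lambda_0$.

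Consider a ball $\BB(X_1,\rho)$ such that $\min(R(X_1,\lambda_0),\lambda_0)\ge C_2\rho$,
with $C_2$ large. The lifting is available, with the same $w_0$, at every
$X_0\in\BB(X_1,C_2\rho/2)$. Take $\lambda=\ell/(2\lambda_0)$ and $T=Ch/(\rho\ell^k)$. By
\eqref{ball}, if $X_0+\rho\Phi(y)\in E$, then $\tau_U(y,\lambda)\le T$. Proposition
\ref{PU} gives
$$|\{y\in Q_1;\ X_0+\rho\Phi(y)\in E\}|\le C\lambda_0^{-1}(h/\rho)^p\ell^{-k-\beta}.$$
For fixed $y$, the map $X_0\mapsto X_0+\rho\Phi(y)$ is the flow of a field of size
$O(\rho)$ in $C^1$. Its Jacobian is close to $1$, and its image contains $\BB(X_1,\rho)$.
Integrating in $X_0$, we obtain
$$|E\cap\BB(X_1,\rho)|\le C\rho^{d+1}\lambda_0^{-1}(h/\rho)^p\ell^{-k-\beta}.$$
Recall that $R(\cdot,\lambda_0)$ is Lipschitz. By Proposition \ref{Pcrude}, the part of
$\BB(0,1)$ where $\min(R(\cdot,\lambda_0),\lambda_0)$ lies between $C_2\rho$ and
$2C_2\rho$ can be covered by such balls, with total volume at most
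$C\rho\lambda_0^{-C_0}$. The set where $R(\cdot,\lambda_0)=0$ is null. Since $p<1$, the
sum over dyadic $\rho$ converges, and \eqref{final} is proved.

Let $q=k+\beta_0$ and $|z|<h$. Almost everywhere outside $E$, we have
$|\tilde u(X+z)-\tilde u(X)|\le\ell$. Integrating \eqref{final} against
$\ell^{q-1}d\ell$ gives
$$\int_{\BB(0,1)}|\tilde u(X+z)-\tilde u(X)|^q\,dX
\le Ch^q+Ch^{p-(C_0+1)\eps-(\beta-\beta_0)} .$$
The constant $C_0$ does not depend on $p,\beta,\eps$. So the last exponent can be taken
arbitrarily close to $1$, and $\tilde u\in W^{s,q}_{loc}(\BB(0,1))$ for all $s<1/q$. The
same holds for $u=V(X,\tilde u)$. This proves Theorem \ref{T1}, and Theorem \ref{T2} for
$d\ge3$. For $d\le2$, the last inequality remains true with the power $k+1/2$ on the
left, since $\tilde u$ is bounded. This completes the proof of Theorem \ref{T2}.
\end{proof}

\section{About the non degeneracy condition and optimality}\label{s5}

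The equivalence of \eqref{alpha} and \eqref{Hk} is known \cite{BJ,Ju}. We recall the
reason. Let $k$ be the integer part of $1/\alpha$. If \eqref{Hk} fails at $(X,v_0)$, then
some function $\sigma_0+a(X,v)\cdot\sigma$ is $O(|v-v_0|^{k+1})$. Its sublevel sets have
measure at least $c\eps^{1/(k+1)}$, which contradicts \eqref{alpha}.

For the converse, we use \cite[Lemma 4]{BJ}. Consider a continuous family of $C^k$
functions on a compact interval, with parameters in a compact set, whose first $k$
derivatives never vanish together. That lemma bounds the measure of their sublevel sets
by $C\eps^{1/k}$, uniformly. Under \eqref{Hk}, it applies to
$\sigma_0+a(X,v)\cdot\sigma$ when $|\sigma|\ge c$. When $|\sigma|<c$ and $\eps$ is small,
the sublevel set is empty. This gives \eqref{alpha}.

Optimality follows from the oscillating solutions of \cite{DW,Ju}. For $k\ge d$, take
$a=(v,\dots,v^{d-1},v^k)$ and $g=0$, so that \eqref{Hk} holds. Let $U(t,x_d)$ be a smooth,
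periodic, nonconstant solution of $\partial_tU+U^k\partial_{x_d}U=0$ on a short time
interval. The functions
$$u_\lambda(t,x)=\lambda\,U(t,x_d/\lambda^k),\qquad0<\lambda\le1,$$
are uniformly bounded classical solutions of \eqref{eq}. Their local $W^{s,1}$ norms are
at least $c\lambda^{1-ks}$ for small $\lambda$. So the bound of Theorem \ref{T1} cannot
hold for any $s>1/k$.

\end{document}
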